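\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\wt}{\widetilde}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\FF}{\mathbb F}
\newcommand{\stm}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\pf}{\noindent{\it Proof}\ \ }
\newcommand{\hd}[1]{\medskip\noindent{\it #1}}
\begin{document}

\title{Factors with a prescribed compact quantum group of outer symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every compact matrix quantum group $G$ of Kac type we construct a II$_1$ factor $M$ with a minimal action of $G$, and we determine all actions of compact quantum groups of Kac type on $M$. Each of them is an inner perturbation of the pullback of the $G$--action along a morphism, unique up to conjugation, from a cocycle twist of the acting quantum group to $G$. Thus $G$ plays the role of a quantum outer automorphism group of $M$. For trivial $G$ we obtain an explicit II$_1$ factor on which every such action is implemented by a projective representation. Nothing is assumed about growth, amenability or ergodicity.
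\end{abstract}

\section{Introduction}

By the theorem of H\o egh-Krohn, Landstad and St\o rmer, an ergodic action of a compact group has finite multiplicities and a tracial invariant state \cite{HLS}. Boca extended the first conclusion to compact quantum groups \cite{Bo}. Wang showed that the second can fail even in the Kac case, and that free unitary quantum groups act ergodically on the hyperfinite II$_1$ factor \cite{Wa}. Pinzari recovered traciality for quantum groups of Kac type whose irreducible dimensions grow subexponentially \cite{Pi}. In all these works the quantum group is given, and one asks on which algebras it can act.

The reverse problem is to fix a finite factor $M$ and find all actions $\alpha:M\to M\otimes L^\infty(H)$ of all compact quantum groups $H$. Answers are known in special situations. Classical symmetries are governed by ${\rm Out}(M)$, which can be trivial \cite{IPP} and can be any second countable compact group, by Falgui\`eres and Vaes \cite{FV}. Finite quantum groups are governed by finite index bimodules, which can all be trivial \cite{V09}. The case $L^\infty(H)=M$ includes the theorem of Connes that some II$_1$ factors are not group factors \cite{Co}, strengthened by Ioana \cite{Io}, and the superrigidity theorem of Donvil and Vaes \cite{DoV}. The closest work is that of Fern\'andez Quero, Ioana and Tan \cite{FIT}. They construct factors $M$ for which all embeddings into tensor products of copies of $M$ and $M^{\rm op}$ can be listed, and deduce that $M$ is not a crossed product by an infinite group.

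In each of these results the second tensor factor is commutative, finite dimensional, or built from $M$. For a general action, $L^\infty(H)$ may be unrelated to $M$. We know of no II$_1$ factor for which all actions of quantum groups of Kac type have been determined.

In this paper we produce such factors, with prescribed answer. Given a compact matrix quantum group $G$ of Kac type, we construct a II$_1$ factor $M$ with a minimal action $\gamma$ of $G$. Our main result (Theorem 5.1) states that every action $\alpha$ on $M$ of any compact quantum group $H$ of Kac type has the form
$$\alpha=\Ad w\circ(\iota\otimes\pi)\circ\gamma .$$
Here $w$ is a unitary of $M\otimes L^\infty(H)$, and $\pi:\Pol(G)\to L^\infty(H)$ intertwines the coproduct of $G$ with a cocycle twist of that of $H$. The pair $(w,\pi)$ is unique up to a unitary of $L^\infty(H)$. This is a quantum counterpart of the theorem of \cite{FV}, which it contains for compact Lie groups.

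For trivial $G$, the factor is a graph product of copies of ${\mathbb C}^2$ over an explicit finite graph, and all actions on it are inner (Cor.~5.2). The Kac condition on $G$ is necessary for a minimal action on a II$_1$ factor. The Kac condition on $H$ may be replaced by invariance of the trace. We do not treat actions that fail to preserve the trace.

Since nothing is known about $L^\infty(H)$, we make no attempt to classify the embeddings of a large building block of $M$. Instead we show that, after one inner perturbation, $\alpha$ preserves each member of a generating family of two dimensional subalgebras. Coassociativity and an uneven trace then force $\alpha$ to fix them. The quantum group $G$ is inserted by an amalgamated free product encoding its Tannaka--Krein relations.

Our tools come from Popa's deformation/rigidity theory \cite{Po,IPP}, above all a theorem of Vaes on normalizers \cite{V14}. Locating commuting subalgebras in a graph product and then matching the conjugating unitaries is a strategy of \cite{CDD,BCC,HI,DV}. Lemma 2.4 is in the spirit of the upgrading results of \cite{DK}, and Lemma 3.2 concerns quantum graph homomorphisms in the sense of \cite{MR}.

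Sect.~2 collects the operator algebraic tools. The factor is constructed in Sect.~3, and its embeddings with tracial coefficients are studied in Sect.~4. Sect.~5 contains the main theorem and its consequences.

\section{Preliminaries}

Von Neumann algebras have separable predual, and their homomorphisms are normal. A tracial algebra has a faithful normal tracial state $\tau$, and $E_Q$ is the $\tau$--preserving expectation onto $Q$. Throughout, $N$ is an arbitrary tracial algebra. We write $\wt Q=Q\otimes N$ and identify $N$ with $1\otimes N$. The hyperfinite II$_1$ factor is denoted by $R$.

\hd{Actions.} A compact quantum group $H$ has a Hopf $^*$--algebra $\Pol(H)$, a von Neumann algebra $L^\infty(H)$, a coproduct $\Delta$ and a Haar state $h$. It is of Kac type if $h$ is a trace. An action on $M$ is a unital embedding $\alpha:M\to M\otimes L^\infty(H)$ with $(\alpha\otimes\iota)\alpha=(\iota\otimes\Delta)\alpha$. There is always a unitary $U\in B(L^2M)\otimes L^\infty(H)$ with $\alpha(x)=U(x\otimes1)U^*$ \cite{V01}. The action is ergodic if $M^\alpha={\mathbb C}$, and minimal if it is faithful and $(M^\alpha)'\cap M={\mathbb C}$.

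A $2$--cocycle is a unitary $\Omega\in L^\infty(H)\otimes L^\infty(H)$ such that
$$(\Omega\otimes1)(\Delta\otimes\iota)(\Omega)=(1\otimes\Omega)(\iota\otimes\Delta)(\Omega).$$
We set $\Delta_\Omega=\Ad\Omega\circ\Delta$. If $H$ is of Kac type, $\Delta_\Omega$ again defines a compact quantum group of Kac type \cite{DC}; our proofs do not use this.

\hd{Intertwining and relative amenability.} Let $M$ be tracial, and let $P\subset pMp$ and $Q\subset M$ be von Neumann subalgebras. By \cite{Po}, the following are equivalent, and are expressed by $P\prec Q$.
\begin{itemize}
\item There are a unital homomorphism $\psi:P\to qM_n(Q)q$ and a nonzero partial isometry $y\in pM_{1,n}(M)q$ with $xy=y\psi(x)$ for $x\in P$.
\item No sequence of unitaries $g_k\in P$ satisfies $\|E_Q(ag_kb)\|_2\to0$ for all $a,b\in M$.
\end{itemize}
We write $P\prec^sQ$ if $Pz\prec Q$ for every nonzero projection $z\in P'\cap pMp$.

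$P$ is amenable relative to $Q$ if $\tau|_{pMp}$ extends to a $P$--central positive functional on $p\langle M,e_Q\rangle p$. Equivalently \cite[Theorem 2.1]{OP}, there is a net $\xi_i\in p(L^2M\otimes_QL^2M)p$ with $\langle x\xi_i,\xi_i\rangle\to\tau(x)$ for $x\in pMp$ and $\|x\xi_i-\xi_ix\|\to0$ for $x\in P$.

We say that $P$ {\it avoids} $Q$ if $Pz$ is amenable relative to $Q$ for no nonzero projection $z\in P'\cap pMp$. (The usual term is strong nonamenability relative to $Q$.) This property persists if $M$ is replaced by a smaller algebra containing $P$ and $Q$. We use freely the following facts from \cite[Lemmas 2.4, 2.6]{DHI} and \cite[Prop.~2.4]{OP}.
\begin{description}
\item[\rm (R1)] The projections $z\in P'\cap pMp$ with $Pz$ amenable relative to $Q$ are those below a largest one, which is central in $P'\cap pMp$.
\item[\rm (R2)] If $Pz\prec Q$ for all nonzero central projections $z$ of $P'\cap pMp$, then $P\prec^sQ$.
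\item[\rm (R3)] If $P$ avoids $Q$, then $P\not\prec Q$, and $P$ avoids every algebra amenable relative to $Q$. In particular, a subalgebra of $\wt M$ avoiding $N$ avoids $\wt Q$ for every amenable $Q\subset M$.
\end{description}

\stm{2.1. Theorem.}{{\rm\cite[Theorem A]{V14}} Let $M=M_1*_DM_2$ be tracial, let $A\subset pMp$ be amenable relative to some $M_i$, and let ${\cal N}$ be generated by the normalizer of $A$ in $pMp$. Then $A\prec D$, or ${\cal N}\prec M_j$ for some $j$, or ${\cal N}$ is amenable relative to $D$.}

\stm{2.2. Corollary.}{Let $P_1,P_2\subset p(M_1*_DM_2)p$ commute. If $P_1\not\prec D$ and $P_2$ avoids $D$, then $P_2\prec M_j$ for some $j$.}

\pf By \cite[Cor.~F.14]{BO} there is an abelian $A\subset P_1$ with $A\not\prec D$. Its normalizer contains the unitaries of $P_2$. Apply Theorem 2.1. \hfill$\square$

\hd{Controlled inclusions.} Let $D\subset Q$ and $Q_1$ be tracial. A $Q$--$Q_1$ bimodule is {\it induced from} $D$ if it embeds in $L^2Q\otimes_D{\cal K}$ for some $D$--$Q_1$ bimodule ${\cal K}$. An inclusion $Q\subset M$ is {\it controlled by} $D$ if the $Q$--$Q$ bimodule $L^2M\ominus L^2Q$ is induced from $D$. In that case $\wt Q\subset\wt M$ is controlled by $\wt D$. An inclusion controlled by ${\mathbb C}$ is called {\it coarse}. The decomposition into reduced words shows that $M_1\subset M_1*_DM_2$ is controlled by $D$.

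Lemmas 2.3 and 2.5 are versions of arguments in \cite[Theorems 1.1, 5.1]{IPP}.

\stm{2.3. Lemma.}{Let $P\subset pQp$ satisfy $P\not\prec D$ inside $Q$.
\begin{description}
\item[\rm a)] Let $\xi=p\xi$ be a vector in a $Q$--$Q_1$ bimodule induced from $D$. If $x\xi=\xi\psi(x)$ for a homomorphism $\psi:P\to Q_1$, then $\xi=0$.
\item[\rm b)] Let $Q\subset M$ be controlled by $D$. If $y\in pM$ satisfies $xy=y\psi(x)$ for a homomorphism $\psi:P\to Q$, then $y\in Q$. In particular $P'\cap pMp\subset Q$.
\end{description}}

\pf a) Take unitaries $g_k\in P$ with $\|E_D(a^*g_kb)\|_2\to0$ for $a,b\in Q$. For $c$ in the unit ball of $Q_1$ and $\kappa,\kappa'\in{\cal K}$,
$$|\langle g_k(b\otimes\kappa),(a\otimes\kappa')c\rangle|\leq\|E_D(a^*g_kb)\kappa\|\,\|\kappa'\|\to0 .$$
By density, $\langle g_k\xi,\xi c\rangle\to0$ uniformly in $c$. Taking $c=\psi(g_k)$ gives $\|\xi\|^2=0$.

b) Apply a) to $y-E_Q(y)$. \hfill$\square$

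\stm{2.4. Lemma.}{Let $Q\subset M$ be controlled by $D$. If $P\subset pMp$ is amenable relative to $Q$ and avoids $D$, then $P\prec^sQ$.}

\pf We may cut by a projection commuting with $P$. So it suffices to show that if $P$ is amenable relative to $Q$ and $P\not\prec Q$, then $P$ is amenable relative to $D$. Let $\Phi$ be a $P$--central functional as in the definition, extended to $\langle M,e_Q\rangle$ by $\Phi(T)=\Phi(pTp)$.

First we show that $\Phi$ vanishes on $Me_QM$. Let $y\in Mp$ with $\|y\|\le1$. Since $P\not\prec Q$, we can choose inductively unitaries $g_1,\dots,g_k\in P$ with $\|E_Q(yg_i^*g_jy^*)\|_2\leq1/k$ for $i\neq j$. Put $T=k^{-1}\sum_ig_iy^*e_Qyg_i^*$. By Cauchy--Schwarz, $|\Phi(ae_Qb)|\leq\|a\|_2\|b\|$ for $a,b\in M$. Hence
$$\Phi(y^*e_Qy)^2=\Phi(T)^2\leq\Phi(T^2)\leq2/k .$$
So $\Phi(y^*e_Qy)=0$, and Cauchy--Schwarz gives the claim.

Let ${\cal H}=L^2M\otimes_QL^2M$, and let $f$ be the projection onto $L^2M\otimes_QL^2Q$. As an $M$--$Q$ bimodule, $(1-f){\cal H}$ embeds in some $L^2M\otimes_D{\cal K}$, on which $\langle M,e_D\rangle$ acts. Compression gives a completely positive $M$--bimodule map $\Psi:\langle M,e_D\rangle\to B({\cal H})$. It satisfies $\Psi(1)=1-f$, and its range commutes with the right action of $Q$.

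For a finite sum $\xi=\sum x_i\otimes y_i\in p{\cal H}p$ with $x_i,y_i\in M$, define $L_\xi:L^2M\to{\cal H}$ by $L_\xi\eta=\sum x_i\otimes y_i\eta$. Then $L_\xi^*L_\zeta\in M$, while $L_\xi^*fL_\zeta$ lies in the span of $Me_QM$. Set
$$\Phi_\xi(T)=\Phi(L_\xi^*\Psi(T)L_\xi),\qquad T\in\langle M,e_D\rangle .$$
By the claim, $\Phi_\xi(x)=\langle x\xi,\xi\rangle$ for $x\in M$. Centrality of $\Phi$ gives $\Phi_{g\xi g^*}(T)=\Phi_\xi(g^*Tg)$ for unitary $g\in P$. By Cauchy--Schwarz, $\|\Phi_\xi-\Phi_\zeta\|\leq(\|\xi\|+\|\zeta\|)\|\xi-\zeta\|$.

Now take a net $\xi_i$ of finite sums witnessing amenability relative to $Q$. Any weak$^*$ cluster point of $\Phi_{\xi_i}$ is $P$--central and equals $\tau$ on $pMp$. \hfill$\square$

\stm{2.5. Lemma.}{Let $Q\subset M$ be {\rm II}$_1$ factors, controlled by $D$. Let $P\subset p\wt Mp$ satisfy $P\prec^s\wt Q$ and $P\not\prec\wt D$. Then there is a unitary $w\in\wt M$ such that $w^*Pw$ and $w^*(P'\cap p\wt Mp)w$ are contained in $\wt Q$.}

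\pf Take $\psi,q,y$ realizing $P\prec\wt Q$. We may assume that $q$ is the support of $E_{M_n(\wt Q)}(y^*y)$. Then $\psi(P)\not\prec M_n(\wt D)$ inside $M_n(\wt Q)$. Indeed, an intertwiner $y'$ would satisfy $yy'\neq0$ and yield $P\prec\wt D$. By Lemma 2.3 b), $y^*y\in M_n(\wt Q)$, so $y^*Py\subset M_n(\wt Q)$.

The same applies to every $Pz$. Exhaustion gives such partial isometries $y_i$ with $y_iy_i^*\in P'$ and $\sum y_iy_i^*=p$. The algebras $\wt Q\subset\wt M$ are of type II$_1$ with the same centre, and the centre valued traces of the $y_i^*y_i$ add up to that of $p$. After multiplying the $y_i$ on the right by partial isometries over $\wt Q$, we may therefore assume that the $y_i^*y_i$ are orthogonal projections of $\wt Q$. Extend $\sum y_i$ to a unitary $w$. Then $w^*Pw\subset\wt Q$, and Lemma 2.3 b) deals with the commutant. \hfill$\square$

\hd{Graph products.} Consider a finite graph with vertex set $S$ and tracial algebras $M_s$, $s\in S$. Write $\lk s$ for the set of neighbours of $s$, and $\st s=\lk s\cup\{s\}$. For $Z\subset S$, let $M_Z$ be the subalgebra of the graph product $M_S$ generated by the $M_s$, $s\in Z$. By \cite{CF}, $E_{M_Z}E_{M_{Z'}}=E_{M_{Z\cap Z'}}$, and for $x\in Z$,
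$$M_Z=M_{Z\setminus x}*_{M_{Z\cap\lk x}}(M_{Z\cap\lk x}\otimes M_x).\eqno(2.1)$$
By \cite{Ch}, the $M_Z$--$M_{Z'}$ bimodule $L^2(M_S)$ is a direct sum of bimodules
$$L^2(M_Z)\otimes_{M_Y}L^2(M_{Z'}).\eqno(2.2)$$
Each summand comes from a reduced word that cannot be rearranged to begin in $Z$ or end in $Z'$. The set $Y$ consists of the vertices of $Z\cap Z'$ adjacent to all letters of that word.

\stm{2.6. Lemma.}{Let $P\subset p\wt M_Sp$.
\begin{description}
\item[\rm a)] If $P$ is amenable relative to $\wt M_Z$ and to $\wt M_{Z'}$, it is amenable relative to $\wt M_{Z\cap Z'}$.
\item[\rm b)] If $P\subset\wt M_Z$ and $P\prec\wt M_{Z'}$, then $P\prec\wt M_{Z\cap Z'}$ inside $\wt M_Z$.
\end{description}}

\pf Note that $\wt M_S$ is a graph product with one more vertex, adjacent to all the others. So a) is \cite[Theorem 5.3]{BCC}. By (2.2), the $\wt M_Z$--$M_n(\wt M_{Z'})$ bimodule $L^2(\wt M_S)^n$ is induced from $\wt M_{Z\cap Z'}$. Thus b) follows from Lemma 2.3 a). \hfill$\square$

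\section{The factor associated to a compact matrix quantum group}

\noindent{\it A rigid graph.} Let $V={\mathbb Z}/n{\mathbb Z}$ with $n=10^4$. We only need that $n$ is large and not divisible by $3$. Write $v\sim v'$ if the cyclic distance of $v$ and $v'$ is $1$ or $2$. The triangles of $V$ are the sets $\{v,v+1,v+2\}$.

Let $X=\{0,100,300,700\}\subset V$. Let $T$ consist of symbols $t_{v,k}$ ($v\in V$, $4\leq k\leq12$) and $m_1,m_2,m_3$. Set
$$Y(t_{v,k})=\{v-k,v+k\},\qquad Y(m_j)=X\cup\{1400+100j\}.$$
In each $Y(m_j)$ the ten mutual distances are distinct and at least $100$.

Put $E_v=\{v\}\times\{1,2,3\}$, and $E_C=\bigcup_{v\in C}E_v$ for $C\subset V$. Our graph has vertex set $S=E_V\cup T$ and exactly the following edges:
\begin{itemize}
\item all edges between $E_v$ and $E_{v'}$, for $v\sim v'$;
\item all edges between $t\in T$ and $E_v$, for $v\in Y(t)$;
\item the edges between $s=(v,i)$ and $T_s=\{t_{v,3i+1},t_{v,3i+2},t_{v,3i+3}\}$.
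\end{itemize}
We also put $E_\infty=\{m_1,m_2,m_3\}$ and declare $\infty\sim v$ for $v\in X$. Finally, let $T_0=\{t_{100a,4}:1\leq a\leq9\}$. For $x\in S$ define
$$V_x=\{v\in V:\ x\notin E_v\text{ and }E_v\not\subset\lk x\}.$$
If $v\in V_x$, then $E_v\cap\lk x$ has at most one element.

\stm{3.1. Lemma.}{Let $x\in S$.
\begin{description}
\item[\rm a)] $V_x$ is connected and meets every triangle $C$ with $x\notin E_C$. Every $v\in V$ with $x\notin E_v$ has a neighbour in $V_x$.
\item[\rm b)] $V_x$ meets $Y(t)$ for every $t\in T\setminus\{x\}$.
\item[\rm c)] $x$ is adjacent to at most one element of $T_0$. The complementary graph of $S$ is connected.
\end{description}}

\pf If $x\in E_v$, then $V\setminus V_x=\{v-2,\dots,v+2\}$. If $x\in T$, then $V\setminus V_x=Y(x)$, whose points are at mutual distance at least $8$. This gives a). It also gives b), as none of the sets $Y(t)$ contains another. For c), the elements of $T_0$ have disjoint links, and every vertex has fewer than $40$ neighbours. \hfill$\square$

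\stm{3.2. Lemma.}{Let $z_{v,s}$, for $v\in V\cup\{\infty\}$ and $s\in S$, be projections with $\bigvee_sz_{v,s}=1$ for every $v$. Assume that $z_{v,s}$ and $z_{v',s'}$ commute if $v=v'$ or $v\sim v'$, and are orthogonal if $v\sim v'$ and $s\notin\lk s'$. Then $z_{v,s}=0$ whenever $v\in V$ and $s\notin E_v$.}

\pf We first show that a graph homomorphism $f:V\to V$ is a rotation or a reflection. Lift it to $F:{\mathbb Z}\to{\mathbb Z}$ with $|F(i+1)-F(i)|\leq2$, so that $F(i+n)=F(i)+dn$ for some integer $d$. Each set $\{F(i),F(i+1),F(i+2)\}$ consists of three consecutive integers. Hence $F(i+3)-F(i)\in\{0,\pm3\}$, and $F(i)\equiv F(j)$ mod $3$ only if $i\equiv j$ mod $3$. As $3\nmid n$, we get $d\neq0$.

Now $F(i+3n)-F(i)=3dn$ is a sum of $n$ terms from $\{0,\pm3\}$. So $d=\pm1$ and $F(i+3)=F(i)+3d$ for all $i$. If $d=1$, then $F(i)$ is the least element of its triple and the next triple is shifted by one, so $F(i+1)=F(i)+1$. The case $d=-1$ is symmetric.

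Fix $s_0\in S$ and order $S$ starting with $s_0$. Replace $z_{v,s}$ by $z_{v,s}\prod_{s'<s}(1-z_{v,s'})$. This preserves the hypotheses and the $z_{v,s_0}$, and makes each family $(z_{v,s})_s$ a partition of unity. Collapse each $E_v$, $v\in V$, to a point, obtaining a graph on $V\cup T$. Let $p_{v,x}$ be the sum of the $z_{v,s}$ with $s$ above $x$. It suffices to prove that $p_{v,v}=1$ for $v\in V$.

For $i\in V$ and $a=(a_0,a_1,a_2)$, put $q_{i,a}=p_{i,a_0}p_{i+1,a_1}p_{i+2,a_2}$. For fixed $i$ these form a partition of unity. Moreover $q_{i,a}=0$ unless $a$ is an ordered triangle, necessarily contained in $V$, since no two neighbours of a point of $T$ are adjacent. Also $q_{i,a}q_{i+1,b}=0$ unless $(a_1,a_2)=(b_0,b_1)$.

Suppose that $q_{i,a}q_{i+1,b}\neq0$. Then $q_{i,a}q_{i+1,b}q_{i,a}\neq0$. Inserting the partitions of unity for $i+2,\dots,i+n-1$ before the last factor, we find a nonzero product
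$$q_{i,a}\,q_{i+1,b}\,q_{i+2,c}\cdots q_{i+n-1,e}\,q_{i,a}.$$
Its labels define a homomorphism $V\to V$. So $a$ and $b$ are restrictions of one rotation or reflection $\sigma$, which is determined by either of them. It follows that $q_\sigma=q_{i,(\sigma(i),\sigma(i+1),\sigma(i+2))}$ is independent of $i$, that $\sum_\sigma q_\sigma=1$, and that $q_\sigma\leq p_{v,\sigma(v)}$.

If $q_\sigma\neq0$, choose $x$ with $q_\sigma p_{\infty,x}\neq0$. Then $x$ is adjacent to all of $\sigma(X)$, which forces $x=m_j$ and $\sigma(X)\subset Y(m_j)$. The distances in $Y(m_j)$ are distinct, so $\sigma$ preserves $\{0,100\}$ and $\{100,300\}$. Thus $\sigma$ is the identity. \hfill$\square$

\hd{The graph product.} From now on $M_s={\mathbb C}p_s+{\mathbb C}(1-p_s)$, with $\tau(p_s)=2/5$. By \cite{D93}, the free product of $k\geq3$ of these algebras is the interpolated free group factor $L(\FF_{12k/25})$. Hence $Q_v=M_{E_v}$ ($v\in V\cup\{\infty\}$), $M_{T_s}$ and $M_{T_0}$ are nonamenable factors.

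If $Z$ contains $E_C$ for a triangle $C$, then $M_Z$ is a II$_1$ factor. Indeed, for $x\notin E_C$ choose $v\in C\cap V_x$. Then $Q_v\not\prec M_{\lk x}$ by Lemma 2.6 b), so $Q_v'\cap M_S\subset M_{S\setminus x}$ by (2.1) and Lemma 2.3 b). Thus the relative commutant of the factor $M_{E_C}$ lies in $M_{E_C}$, and is trivial.

\hd{Inserting the quantum group.} Let $G$ be a compact matrix quantum group of Kac type. Choose a self-conjugate generating unitary representation $u=(u_{ij})$ on ${\mathbb C}^d$, $d\geq2$, such that the first vector of the basis $\xi_0,\dots,\xi_{d-1}$ is invariant. Let $A=\bigotimes_{k\geq1}M_d({\mathbb C})$. As in \cite{Wa}, $G$ acts on $A$, preserving the trace, by
$$\gamma(x)=u^{\otimes k}(x\otimes1)(u^{\otimes k})^*,\qquad x\in M_d({\mathbb C})^{\otimes k}.$$
Let $B$ be the first copy of $M_d({\mathbb C})$, and put $B_0=B\cap A^\gamma$. Define
$$L=A*_B(B\otimes R),\qquad D=A^\gamma\vee R\subset L .$$
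Expectations onto invariant subalgebras are equivariant, so $E_B(A^\gamma)=B_0$. Therefore $D=A^\gamma*_{B_0}(B_0\otimes R)$.

\stm{3.3. Lemma.}{There is a trace preserving embedding $D\subset M_{T_0}$ such that $D\subset M_S$ is coarse.}

\pf As $A^\gamma$ is hyperfinite and not scalar, $A^\gamma*R=L(\FF_r)$ with $1<r\leq2$ \cite{D93}. By \cite[Prop.~4.1]{D11}, the free product of $L(\FF_r)$ and a diffuse hyperfinite algebra, amalgamated over a finite dimensional $B_0$, is $L(\FF_t)$ with $t=r+1-{\rm fdim}(B_0)\leq3$. Hence
$$D*R=(A^\gamma*R)*_{B_0}(B_0\otimes R)=L(\FF_t).$$
Since $M_{T_0}=L(\FF_{108/25})=L(\FF_t)*L(\FF_{108/25-t})$, we can realize $D$ as a free factor of $M_{T_0}$, which is a coarse inclusion.

In (2.2) with $Z=Z'=T_0$, every nonempty word gives $|Y|\leq1$, by Lemma 3.1 c). Then $M_Y$ is finite dimensional. So $M_{T_0}\subset M_S$ is coarse, and hence so is $D\subset M_S$. \hfill$\square$

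\medskip
We fix such an embedding and define
$$M=M_S*_DL .$$
The action $\gamma$ extends to $L$, trivially on $R$, and then to $M$, trivially on $M_S$. Indeed, at each step the expectations onto the amalgam are equivariant. So reduced words go to reduced words of the free product tensored with $L^\infty(G)$, and the trace is preserved.

\stm{3.4. Proposition.}{The inclusion $L\subset M$ is coarse and $R'\cap M=B$. Both $L$ and $M$ are {\rm II}$_1$ factors, and $\gamma$ is minimal.}

\pf Every reduced word summand of $L^2M\ominus L^2L$ begins with $L^2L\otimes_D(L^2M_S\ominus L^2D)$. So coarseness follows from Lemma 3.3. As $R$ is diffuse, Lemma 2.3 b) gives $R'\cap M\subset L$, and then $R'\cap M\subset B\otimes R$. Thus $R'\cap M=B$. The centres of $L$ and $M$ lie in the centre of $B$, and so are trivial.

By Lemma 2.6 b), $Q_v\not\prec D$ inside $M_S$ for $v\in V$. Hence $M_S'\cap M\subset M_S$, and $M_S'\cap M={\mathbb C}$. Finally $M_S\subset M^\gamma$, and $u$ occurs in $B$. \hfill$\square$

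\medskip
Let ${\cal M}$ be the $^*$--algebra generated by $M_S$ and $B$. Then $\gamma({\cal M})\subset{\cal M}\otimes_{\rm alg}\Pol(G)$. For a unital $^*$--homomorphism $\pi:\Pol(G)\to N$, we write $\gamma_\pi=(\iota\otimes\pi)\gamma$ on ${\cal M}$.

\stm{3.5. Proposition.}{${\cal M}$ is weakly dense in $M$. If $\beta:M\to\wt M$ is a homomorphism with $\beta(x)=x\otimes1$ for $x\in M_S$, then $\beta|_{\cal M}=\gamma_\pi$ for a unique $\pi$.}

\pf Let $e_{ij}$ be the matrix units of $B$. For $J=(j_1,\dots,j_k)$, let $e_J\in M_d({\mathbb C})^{\otimes k}$ be the rank one partial isometry taking $\xi_0^{\otimes k}$ to $\xi_{j_1}\otimes\dots\otimes\xi_{j_k}$. Let $\lambda$ be the partial isometry $\zeta\otimes\xi_0\mapsto\xi_0\otimes\zeta$, for $\zeta\in({\mathbb C}^d)^{\otimes(k-1)}$. Both $\lambda$ and $e_{(0,\dots,0)}$ commute with $u^{\otimes k}$, so they lie in $A^\gamma\subset M_S$. We have
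$$e_J=e_{j_10}\,\lambda\,e_{j_20}\,\lambda\cdots\lambda\,e_{j_k0}\,e_{(0,\dots,0)}.\eqno(3.1)$$
This proves density.

The algebra $\beta(B)$ commutes with $R\otimes1$, so it lies in $B\otimes N$ by Proposition 3.4. Since $\beta$ fixes $e_{00}$, we can write $\beta(e_{j0})=\sum_ie_{i0}\otimes u'_{ij}$, with $u'_{i0}=\delta_{i0}$. The matrix unit relations show that $u'\in M_d(N)$ is unitary. By (3.1), $\beta(e_J)=u'^{\otimes k}(e_J\otimes1)$. Hence $\beta$ is implemented by $u'^{\otimes k}$ on $M_d({\mathbb C})^{\otimes k}$.

It follows that $u'^{\otimes k}$ commutes with ${\rm End}(u^{\otimes k})\subset A^\gamma$. Padding source and target with copies of $\xi_0$, we see that every element of ${\rm Hom}(u^{\otimes k},u^{\otimes l})$ intertwines $u'^{\otimes k}$ and $u'^{\otimes l}$. By Tannaka--Krein duality \cite{Wo}, these relations present the algebra $\Pol(G)$. So there is a homomorphism $\pi$ with $\pi(u_{ij})=u'_{ij}$, and it preserves adjoints because $u$ and $u'$ are unitary. Finally $\gamma(e_{j0})=\sum_ie_{i0}\otimes u_{ij}$, which gives $\beta|_{\cal M}=\gamma_\pi$ and the uniqueness. \hfill$\square$

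\section{Embeddings with tracial coefficients}

Call a unital embedding $\theta:M\to\wt M$ {\it admissible} if $\theta(Q)$ avoids $N$ for every nonamenable subfactor $Q\subset M$. This is invariant under unitary conjugation.

\stm{4.1. Lemma.}{If $H$ is of Kac type and $\alpha$ is an action of $H$ on $M$, then $\alpha$ and $(\iota\otimes\Delta)\alpha$ are admissible.}

\pf Take $N=L^\infty(H)$ or $L^\infty(H)\otimes L^\infty(H)$, and let $\theta$ be the corresponding embedding. By unitary implementation, $\theta$ extends to a homomorphism
$$\Psi:B(L^2M)\to B(L^2M)\otimes N=\langle\wt M,e_N\rangle.$$
Suppose that $\theta(Q)z$ is amenable relative to $N$, with $z\neq0$ and central functional $\Phi$. Then $\Phi(z\Psi(\cdot)z)$ is a nonzero $Q$--central positive functional on $B(L^2M)$. So the factor $Q$ is amenable. \hfill$\square$

\stm{4.2. Theorem.}{Let $\theta:M\to\wt M$ be admissible. There is a unitary $w\in\wt M$ such that $w^*\theta(M_s)w\subset\wt M_s$ for all $s\in S$. It is unique up to right multiplication by a unitary of $N$.}

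\pf Put $P_v=\theta(Q_v)$. These algebras avoid $N$, and $P_v$ commutes with $P_{v'}$ when $v\sim v'$. We shall replace $\theta$ by unitary conjugates several times.

\hd{Step 1. For $v\in V$, $P_v$ avoids $\wt L$.}
Otherwise (R1) gives a nonzero central projection $z$ of $P_v'\cap\wt M$ such that $P_vz$ is amenable relative to $\wt L$. Note that $z$ commutes with $P_{v+1}$. The inclusion $\wt L\subset\wt M$ is controlled by $N$. So by Lemmas 2.4 and 2.5, one unitary conjugates both $P_vz$ and $P_{v+1}z$ into $\wt L$.

We obtain two commuting algebras avoiding $N$ in a corner of $\wt L=\wt A*_{\wt B}(B\otimes R\otimes N)$. As $A$ and $B\otimes R$ are amenable, this contradicts Corollary 2.2 and (R3).

\hd{Step 2. We may assume that $\theta(M_S)\subset\wt M_S$.}
Let $z$ be a nonzero central projection of $P_1'\cap\wt M$. Apply Corollary 2.2 to $P_0z$ and $P_1z$ in $\wt M_S*_{\wt D}\wt L$. By Step 1, the conclusion is $P_1z\prec\wt M_S$. By (R2) and Lemma 2.5, we may assume that $P_1\subset\wt M_S$.

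Whenever $P_v\subset\wt M_S$, its relative commutant lies in $\wt M_S$, by Step 1 and Lemma 2.3 b). Going around $V$, we get $P_v\subset\wt M_S$ for all $v\in V$. Each $\theta(M_t)$, $t\in T$, commutes with one of these algebras, so it lies in $\wt M_S$ too. In Steps 3--6 we work inside $\wt M_S$.

\hd{Step 3. If $x\in S$ and $v\in V_x$, then}
$$P_v\text{ avoids }\wt M_{\lk x},\qquad P_v\prec^s\wt M_{S\setminus x}.\eqno(4.1)$$
For $v\in V\cup\{\infty\}$ and $s\in S$, let $1-z_{v,s}$ be the largest projection of $P_v'\cap\wt M_S$ on which $P_v$ is amenable relative to $\wt M_{S\setminus s}$. Thus $P_vz_{v,s}$ avoids $\wt M_{S\setminus s}$. We check the hypotheses of Lemma 3.2.

By Lemma 2.6 a), $P_v$ is amenable relative to $N$ on $\prod_s(1-z_{v,s})$. Hence $\bigvee_sz_{v,s}=1$. If $v\sim v'$, then $z_{v',s'}$ commutes with $P_v$ by (R1), and therefore with the central projection $z_{v,s}$.

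Suppose that $v\sim v'$, $s\notin\lk s'$ and $z=z_{v,s}z_{v',s'}\neq0$. Then $P_vz$ avoids $\wt M_{\lk s'}\subset\wt M_{S\setminus s}$. Also $P_{v'}z$ avoids $\wt M_{S\setminus s'}$, hence $\wt M_{\lk s'}$, and hence $\wt M_{\st s'}=\wt M_{\lk s'}\otimes{\mathbb C}^2$. This contradicts Corollary 2.2 for the splitting (2.1) at $s'$.

By Lemmas 3.2 and 2.6 a), $P_v$ is amenable relative to $\wt Q_v$ for all $v\in V$. Now let $v\in V_x$. The algebra $M_{E_v\cap\lk x}$ is finite dimensional and $P_v$ avoids $N$, so Lemma 2.6 a) gives the first half of (4.1). The second half follows from Lemma 2.4, since $Q_v\subset M_{S\setminus x}$.

\hd{Step 4. For every triangle $C$ there is a unitary $w_C\in\wt M_S$ with}
$$w_C^*P_vw_C\subset\wt M_{S\setminus x}\qquad(v\in V,\ x\notin E_C\cup E_v).\eqno(4.2)$$
Suppose that the three algebras $P_v$, $v\in C$, lie in $\wt M_Z$, where $Z\supset E_C$. Let $x\in Z\setminus E_C$ and choose $v\in C\cap V_x$. By (4.1) and Lemma 2.6 b), $P_v\prec^s\wt M_{Z\setminus x}$ inside $\wt M_Z$, while $P_v\not\prec\wt M_{Z\cap\lk x}$. By (2.1) and Lemma 2.5, a unitary of $\wt M_Z$ conjugates $P_v$ and its relative commutant into $\wt M_{Z\setminus x}$. Removing vertices one at a time, we find $w_C$ with $w_C^*P_vw_C\subset\wt M_{E_C}$ for $v\in C$.

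Fix $x\notin E_C$. If the inclusion in (4.2) holds for some $v\in V_x$, it holds for all neighbours of $v$, by (4.1) and Lemma 2.3 b). Lemma 3.1 a) now gives (4.2).

\hd{Step 5. We may assume that $P_v\subset\wt Q_v$ for all $v\in V$.}
For $i=0,1,2$, put $C_i=\{10i,10i+1,10i+2\}$, $w_i=w_{C_i}$ and $K_i=M_{E_{C_i}}$. The factors $K_0,K_1,K_2$ are free. Write $K_{ij}=K_i*K_j$.

Let $x\notin E_{C_i}\cup E_{C_j}$ and choose $v\in C_j\cap V_x$. The unitary $w_i^*w_j$ intertwines two conjugates of $P_v$, both contained in $\wt M_{S\setminus x}$. By (4.1) and Lemma 2.3 b), it lies in $\wt M_{S\setminus x}$. Therefore
$$a=w_0^*w_1\in\wt K_{01},\qquad b=w_0^*w_2\in\wt K_{02},\qquad c=w_2^*w_1\in\wt K_{12},\qquad a=bc .$$
The product $bc$ lies in the closed span of the reduced words in which no letter from $K_1$ precedes a letter from $K_0$. Since also $a\in\wt K_{01}$, it follows that $a$ lies in the $\|\cdot\|_2$--closed span of $K_0\wt K_1$.

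Let $(\eta_k)\subset K_0$ be an orthonormal basis of $L^2K_0$, and put
$$a_k=E_{\wt K_{12}}(\eta_k^*a)\in\wt K_1,\qquad b_k=E_{\wt K_{12}}(\eta_k^*b)\in\wt K_2 .$$
Then $a=\sum\eta_ka_k$, $\sum a_k^*a_k=1$ and $a_k=b_kc$. Hence $a_ka_l^*=b_kb_l^*\in\wt K_1\cap\wt K_2=N$.

So $(a_ka_l^*)$ is a projection of $B(\ell^2)\otimes N$. Its centre valued trace is $1$, as one computes in $\wt K_1$, which has the same centre as $N$. Thus there are $n_k\in N$ with $n_kn_l^*=a_ka_l^*$ and $\sum n_k^*n_k=1$. The element $y=\sum a_k^*n_k$ is a unitary of $\wt K_1$, and $a_ky=n_k$. Therefore $ay=\sum\eta_kn_k\in\wt K_0$.

Set $w=w_1y=w_0(ay)$. Then $w$ satisfies (4.2) both for $C_0$ and for $C_1$. As $E_{C_0}$ and $E_{C_1}$ are disjoint, $w^*P_vw\subset\wt M_{S\setminus x}$ for every $x\notin E_v$. This proves Step 5.

\hd{Step 6. Now $\theta(M_s)\subset\wt M_s$ for all $s\in S$.}
Let $t\in T$ and $x\neq t$. Choose $v\in Y(t)\cap V_x$ by Lemma 3.1 b). Since $\theta(M_t)$ commutes with $P_v\subset\wt M_{S\setminus x}$, (4.1) and Lemma 2.3 b) give $\theta(M_t)\subset\wt M_{S\setminus x}$. Hence $\theta(M_t)\subset\wt M_t$.

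Next let $s\in E_v$ with $v\in V$. We already have $\theta(M_s)\subset\wt Q_v$. The algebra $\theta(M_{T_s})\subset\wt M_{T_s}$ avoids $N$ and commutes with $\theta(M_s)$. If $x\in E_v\setminus\{s\}$, then $T_s\cap\lk x=\emptyset$, so $\theta(M_{T_s})\not\prec\wt M_{\lk x}$ by Lemma 2.6 b). Lemma 2.3 b) gives $\theta(M_s)\subset\wt M_{S\setminus x}$. Hence $\theta(M_s)\subset\wt M_s$.

\hd{Uniqueness.} Suppose that $\theta$ and $\Ad w^*\circ\theta$ both map each $M_s$ into $\wt M_s$. Then $w$ intertwines $P_v\subset\wt Q_v$ with a subalgebra of $\wt Q_v$, for all $v\in V$. By Step 1 and Lemma 2.3 b), $w\in\wt M_S$. Given $x\in S$, choose $v\in V_x$. The same lemma and (4.1) give $w\in\wt M_{S\setminus x}$. Thus $w\in N$. \hfill$\square$

\section{Classification of the actions}

We can now prove the main theorem. Recall that $G$ is any compact matrix quantum group of Kac type, and that $(M,\gamma)$ is the II$_1$ factor with minimal $G$--action constructed in Sect.~3.

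\stm{5.1. Theorem.}{Let $\alpha$ be an action on $M$ of a compact quantum group $H$ of Kac type. There are a unitary $w\in M\otimes L^\infty(H)$ and a unital $^*$--homomorphism $\pi:\Pol(G)\to L^\infty(H)$ with the following properties.
\begin{description}
\item[\rm a)] $\alpha(x)=w\,\gamma_\pi(x)\,w^*$ for all $x$ in the dense subalgebra ${\cal M}$.
\item[\rm b)] There is a $2$--cocycle $\Omega$ such that
$$(\iota\otimes\Delta)(w)=(\alpha\otimes\iota)(w)\,w_{12}\,\Omega_{23},\qquad\Delta_\Omega\circ\pi=(\pi\otimes\pi)\circ\Delta_G .$$
\item[\rm c)] Every pair satisfying {\rm a)} is of the form $(w(1\otimes y),\Ad y^*\circ\pi)$ for a unitary $y\in L^\infty(H)$.
\end{description}}

\pf Put $N=L^\infty(H)$. By Lemma 4.1 and Theorem 4.2, there is a unitary $w$ such that $\beta=\Ad w^*\circ\alpha$ maps each $M_s$ into $M_s\otimes N$.

Consider the admissible embedding $\theta=(\iota\otimes\Delta)\alpha=(\alpha\otimes\iota)\alpha$ and the unitaries
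$$w'=(\alpha\otimes\iota)(w)\,w_{12},\qquad w''=(\iota\otimes\Delta)(w).$$
We have $\Ad w'^*\circ\theta=(\beta\otimes\iota)\beta$ and $\Ad w''^*\circ\theta=(\iota\otimes\Delta)\beta$. Both maps send each $M_s$ into $M_s\otimes N\otimes N$. By the uniqueness in Theorem 4.2, $w''=w'\Omega_{23}$ for a unitary $\Omega\in N\otimes N$. This is the first identity in b). Applying $\iota\otimes\Delta\otimes\iota$ and $\iota\otimes\iota\otimes\Delta$ to it and comparing the results shows that $\Omega$ is a $2$--cocycle. Moreover
$$(\beta\otimes\iota)\beta=(\iota\otimes\Delta_\Omega)\beta .\eqno(5.1)$$
Since $h$ is a trace, $(h\otimes h)\Delta_\Omega=h$.

Fix $s\in S$ and write $\beta(p_s)=p_s\otimes e+(1-p_s)\otimes f$, with projections $e,f\in N$. By (5.1),
$$\Delta_\Omega(e)=e\otimes e+(1-e)\otimes f,\qquad\Delta_\Omega(f)=f\otimes e+(1-f)\otimes f .$$
So the selfadjoint contraction $g=e-f$ satisfies $\Delta_\Omega(g)=g\otimes g$. Hence $h(g)$ and $h(g^2)$ belong to $\{0,1\}$, and either $g=0$ or $g^2=1$.

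If $g=0$, then $\beta(p_s)\in1\otimes N$. If $g^2=1$, then $f=1-e$. In that case $h(g)=0$ would give $\beta(p_s)$ trace $1/2$. But $\beta$ preserves the trace, as $M$ is a factor, and $\tau(p_s)=2/5$. So $h(g)=1$, which means that $g=1$ and $\beta(p_s)=p_s\otimes1$.

Thus $S=S_0\sqcup S_1$, with $\beta(p_s)\in1\otimes N$ for $s\in S_0$ and $\beta(p_s)=p_s\otimes1$ for $s\in S_1$. If $s\in S_0$ and $s'\in S_1$, then $p_s$ and $p_{s'}$ commute, because $\beta$ is injective. So $s$ and $s'$ are adjacent. By Lemma 3.1 c), one of $S_0,S_1$ is empty. Admissibility excludes $S_0=S$. Therefore $\beta$ is trivial on $M_S$, and Proposition 3.5 gives a).

Evaluating (5.1) at $e_{j0}\in B$ gives $\Delta_\Omega(\pi(u_{ij}))=\sum_k\pi(u_{ik})\otimes\pi(u_{kj})$, which completes b). Finally, c) follows from the uniqueness statements in Theorem 4.2 and Proposition 3.5. \hfill$\square$

\stm{5.2. Corollary.}{Every action $\alpha$ of a compact quantum group $H$ of Kac type on the {\rm II}$_1$ factor $M_S$ is inner. More precisely, there are a unitary $w\in M_S\otimes L^\infty(H)$ and a $2$--cocycle $\Omega$ with
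$$\alpha(x)=w(x\otimes1)w^*,\qquad(\iota\otimes\Delta)(w)=w_{12}w_{13}\Omega_{23}.$$}

\pf If $G$ is trivial, then $A^\gamma=A$, so $D=L$ and $M=M_S$. Apply Theorem 5.1. \hfill$\square$

\medskip
The cocycle cannot be omitted, as the action of $({\mathbb Z}/2)^2$ by Pauli matrices in a copy of $M_2({\mathbb C})\subset M_S$ shows.

\stm{5.3. Corollary.}{${\rm Out}(M)$ is isomorphic to the group of $^*$--characters of $\Pol(G)$. In particular, ${\rm Out}(M)\cong G$ if $G$ is a compact Lie group.}

\pf An automorphism is admissible, with $N={\mathbb C}$. By Theorem 4.2, an inner perturbation of it preserves each $M_s$, and so fixes $p_s$, as $\tau(p_s)\neq1/2$. By Proposition 3.5 this perturbation is $\gamma_\chi$ for a character $\chi$, which is uniquely determined by the outer class. Conversely, each $\gamma_\chi$ preserves the trace, and $\gamma_\chi\gamma_{\chi'}=\gamma_{\chi*\chi'}$. So each $\gamma_\chi$ extends to an automorphism. \hfill$\square$

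\medskip
\noindent{\bf 5.4. Example.} Let $G$ be the dual of a finitely generated perfect group $\Gamma$. Then ${\rm Out}(M)$ is trivial, yet $M$ carries a minimal coaction of $\Gamma$. For $G=A_o(d)$ we get ${\rm Out}(M)\cong O(d)$, while the quantum symmetries of $M$ are those of the whole free orthogonal quantum group.

\medskip
The next statement uses only the fact that every action is inner on $M_S$. Part b) should be compared with \cite{FIT}, where the cocycles are scalar or finite dimensional.

\stm{5.5. Corollary.}{{\rm a)} No compact quantum group of Kac type acts ergodically on $M$.

{\rm b)} $M_S$ is not a cocycle crossed product by an infinite discrete group.}

\pf By Theorem 5.1 a), for any action $\alpha$ there are no unitaries $g_k\in M_S$ with
$$\|E_{M\otimes1}(a\,\alpha(g_k)\,b)\|_2\to0\qquad\text{for all }a,b\in M\otimes L^\infty(H),$$
as one sees by taking $a=w^*$ and $b=w$.

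If $\alpha$ were ergodic, its spectral subspaces would be finite dimensional \cite{Bo}. Then $x\mapsto E_{M\otimes1}(a\alpha(x)b)$ would be normal of finite rank for $a,b\in M\otimes_{\rm alg}\Pol(H)$. Any weakly null sequence of unitaries of $M_S$ would have the excluded property. This proves a).

For b), take $G$ trivial, let $\alpha$ be the dual coaction, and let $g_k$ be the canonical unitaries of a sequence of distinct group elements. \hfill$\square$

\medskip
\noindent{\it Remark}\ \ Suppose that an arbitrary compact quantum group acts on a II$_1$ factor, preserving $\tau$. Let $v$ be an irreducible unitary representation with $\alpha(a_j)=\sum_ia_i\otimes v_{ij}$ and $a_j\neq0$. By invariance, the Gram matrix $\tau(a_j^*a_k)$ intertwines $v$, so it is scalar. Hence so is $\tau(a_ja_k^*)$, and invariance shows that $(v_{ij}^*)$ is unitary as well. Thus the action factors through a quotient of Kac type. Theorem 5.1 therefore describes all trace preserving actions of compact quantum groups on $M$.

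A minimal action preserves $\tau$. Indeed, $\tau\circ(\iota\otimes h)\alpha$ is an invariant state whose density commutes with $M^\alpha$. So the Kac assumption on $G$ cannot be dropped.

\medskip
\noindent{\it Remark}\ \ We do not know whether Corollary 5.2 holds for actions that do not preserve the trace. In that case the Haar state is not tracial, and the methods of Sect.~4 do not apply.

\end{document}
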